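\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title{Symmetry in the sharp isoperimetric and Sobolev inequalities on groups of Heisenberg type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, on all but finitely many groups of Heisenberg type, every isoperimetric set for the horizontal perimeter is a left translate of a set $\{|t|<\varphi(|z|)\}$. On the same groups we establish a P\'olya--Szeg\H{o} type principle with no loss in the constant, for $1\le p\le2$ and for larger $p$ as the dimension grows. It reduces the sharp Sobolev, Gagliardo--Nirenberg and Faber--Krahn inequalities to problems in two variables. We also prove that ground states are cylindrically symmetric. The groups covered include the Heisenberg groups $\mathbb H^n$ with $n\ge7$ and the quaternionic Heisenberg groups of dimension $4n+3$ with $n\ge16$.
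\end{abstract}

\tableofcontents

\section{Introduction and framework}

Let $J_1,\dots,J_k$ be skew-symmetric $m\times m$ matrices such that $J_\lambda=\sum_j\lambda_jJ_j$ satisfies $J_\lambda^2=-|\lambda|^2\mathrm{Id}$ for all $\lambda\in\R^k$. The associated group of Heisenberg type (see \cite{Kap}) is $\G=\R^m\times\R^k$ with the product
\[
(z,t)\cdot(z',t')=\big(z+z',\ (t_j+t_j'+\langle J_jz,z'\rangle)_{1\le j\le k}\big).
\]
Its Haar measure is the Lebesgue measure, its dilations are $(z,t)\mapsto(cz,c^2t)$, and its homogeneous dimension is $Q=m+2k$. We use the left invariant vector fields
\[
X_i=\partial_{z_i}+\sum_j(J_jz)_i\,\partial_{t_j},\qquad Z_j=\partial_{t_j}.
\]
The sub-Laplacian $L=\sum X_i^2$ has carr\'e du champ $\Gamma(u)=\sum(X_iu)^2$, and $P(E)$ denotes the corresponding horizontal perimeter (see \cite{GN}). A set of finite positive measure is \emph{isoperimetric} if it minimizes $P(E)|E|^{-(Q-1)/Q}$. Leonardi and Rigot \cite{LR} proved that such sets exist and that, up to null sets, they are open and bounded with Ahlfors regular boundary. In particular $|\partial E|=0$.

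A function is called \emph{radial} if it depends only on $(|z|,t)$, and \emph{cylindrical} if it depends only on $(|z|,|t|)$. For radial functions,
\begin{equation}\label{grushin}
\Gamma(u)=|\nabla_zu|^2+|z|^2|\nabla_tu|^2 .
\end{equation}

For $p\ge1$ we put $\Lambda=\max(1,p-1)$. We say that $\G$ satisfies the dimension condition $D(p)$ if at least one of the following holds:
\begin{itemize}
\item[(D.1)] $k=1$ and $m\ge8\Lambda+6$.
\item[(D.2)] $m\ge18k+8\Lambda$, and there is a skew-symmetric matrix $I$ with $I^2=-\mathrm{Id}$ that commutes with every $J_j$.
\item[(D.3)] $m\ge1000\Lambda$.
\end{itemize}
In cases (D.1) and (D.3) we set $I=J_1$. The condition is the same for all $p\in[1,2]$, and for each $p$ it excludes only finitely many groups.

Baudoin and Kim \cite{BK} derived Sobolev, Gagliardo--Nirenberg and isoperimetric inequalities from the generalized curvature dimension inequality of \cite{BG}, which holds on $\G$. Their constants are not optimal, and they point to the lack of a rearrangement inequality on the Heisenberg group as the obstacle. The underlying difficulty is that $\G$ has no isometric reflection in a hypersurface.

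Sharp results are known for two inequalities. The first is the critical $L^2$ Sobolev inequality, settled on $\mathbb H^n$ by Jerison and Lee \cite{JL} (see also \cite{FL}) and on groups of Heisenberg type in \cite{YQ,YZ}. The second is the isoperimetric inequality on $\mathbb H^n$, where Pansu's conjecture \cite{Pan} was recently proved by Chen, Kao and Lien \cite{CKL1,CKL2}. In both cases the proofs use an explicit formula for the optimizer. The method of moving planes \cite{BP,GV} and the rearrangements of Franceschi and Monti \cite{FM} need no formula, but they assume radial symmetry from the start. Our purpose is to prove this symmetry without knowing the optimizer.

The first result removes the symmetry assumption from the isoperimetric theorem of \cite{FM}.

\begin{theorem}\label{T:iso}
Assume $D(1)$. Up to a left translation and a null set, every isoperimetric set of $\G$ has the form
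\[
E=\{(z,t):\ |z|<r_0,\ |t|<\varphi(|z|)\}.
\]
Here $\varphi\in C([0,r_0])\cap C^\infty(0,r_0)$ is nonincreasing, $\varphi(r_0)=0$, and
\[
\frac{\varphi'(r)}{\sqrt{r^2+\varphi'(r)^2}}=\frac{k-1}{r^{m-1}}\int_0^r\frac{s^{m+1}\,ds}{\varphi(s)\sqrt{s^2+\varphi'(s)^2}}-\frac{Q\,P(E)}{m(Q-1)|E|}\,r .
\]
\end{theorem}

For $k=1$ this equation describes Pansu's ball, so we obtain another proof of the result of \cite{CKL2} when $n\ge7$. For $k\ge2$ the theorem is, to our knowledge, the first description of the isoperimetric sets that assumes no symmetry.

The second result is a substitute for the missing rearrangement inequality. It appears to be new even on $\mathbb H^n$.

\begin{theorem}[P\'olya--Szeg\H{o} type principle]\label{T:PS}
Let $p\ge1$ and assume $D(p)$. Let $G,W:[0,\infty)\to[0,\infty)$ be nondecreasing and vanish at $0$, with $G$ continuous. For every compactly supported Lipschitz function $u\ge0$ and every $\eta>0$, there is a \emph{cylindrical} compactly supported Lipschitz function $v\ge0$ such that
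\[
\int G(v)\ge\int G(u)-\eta,\qquad
\int\big(\Gamma(v)^{p/2}+W(v)\big)\le\int\big(\Gamma(u)^{p/2}+W(u)\big)+\eta .
\]
\end{theorem}

\begin{corollary}\label{C:sharp}
Assume $D(p)$, and let $p^*=pQ/(Q-p)$.
\begin{itemize}
\item[(1)] Let $1\le r<q\le p^*$ and $\frac1q=\frac\vartheta{p^*}+\frac{1-\vartheta}r$. The best constant in
\[
\|f\|_q\le C\,\|\sqrt{\Gamma(f)}\|_p^{\vartheta}\,\|f\|_r^{1-\vartheta}
\]
equals the best constant for cylindrical functions. In particular it depends on $\G$ only through $m$ and $k$.
\item[(2)] If $p>1$, the Sobolev inequality ($q=p^*$) has a cylindrical extremal.
\item[(3)] Let $\lambda_1(U)$ be the first Dirichlet eigenvalue of $-L$. The infimum of $\lambda_1(U)|U|^{2/Q}$ over bounded open sets equals the infimum over those invariant under $O(m)\times O(k)$.
\end{itemize}
\end{corollary}

For $p=2$ we also obtain the symmetry of every ground state of $-Lu+u=u^{q-1}$.

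\begin{theorem}\label{T:ground}
Assume $D(2)$ and let $2<q<2Q/(Q-2)$. Every minimizer of $\|u\|_q^{-2}\int(\Gamma(u)+u^2)$ is a left translate of a cylindrical function.
\end{theorem}

Section 2 contains the main argument. We prove a Bochner type identity for the length of the angular momentum $z\wedge\nabla_zu$, in which $m-2-2k$ plays the role of a curvature lower bound. The identity holds although most rotations of $z$ are not isometries. It yields $m$ test functions whose second variations have a negative sum unless $u$ is radial. A degree argument provides an axis for which all of them respect the constraint. In Section 3 we apply this to Riemannian approximations of the variational problems.

Several ingredients have classical models. Summing second variations goes back to Lawson and Simons \cite{LS}, and balancing by a degree argument to Hersch \cite{He}. These ideas are combined in \cite{FL,YQ} and in Kalaj's work on rank one symmetric spaces \cite{Kal}. Testing stability with the length of a family of Jacobi fields is an idea of Sternberg and Zumbrun \cite{SZ}. As in \cite{BG}, vertical derivatives are recovered from the skew part of a horizontal derivative. A given isoperimetric set is selected by elliptic approximations also in \cite{CKL2}.

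We close with examples and with the limits of the method. For the Heisenberg group $\mathbb H^n$ we have $m=2n$, and (D.1) reads $n\ge\max(7,4p-1)$. For the quaternionic Heisenberg group we have $m=4n$ and $k=3$, the $J_j$ are left multiplications, and $I$ can be taken to be a right multiplication. Thus (D.2) holds for $p\le2$ when $n\ge16$. Finally, $\R^m$ is a Clifford module, so there are finitely many groups for each $m$, and the Radon--Hurwitz theorem gives
\begin{equation}\label{RH}
k\le2\log_2m+1 .
\end{equation}
We obtain nothing for $\mathbb H^n$ with $n\le6$, or for the octonionic Heisenberg group. We do not address the uniqueness of $\varphi$ when $k\ge2$, and we do not solve the reduced problems of Corollary \ref{C:sharp} in closed form. The function $v$ of Theorem \ref{T:PS} depends on $G$ and $W$ and need not be equimeasurable with $u$.

\section{Stable solutions}

In all of this section $D(p)$ is assumed, and $\beta_0=\Lambda-1$. We fix $\eps\ge0$, put
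\[
\nabla=(X_1,\dots,X_m,\eps Z_1,\dots,\eps Z_k),
\]
and write $-\dv$ for the adjoint of $\nabla$. Let $H^1=\{\psi\in L^2:\nabla\psi\in L^2\}$. We consider smooth solutions of
\begin{equation}\label{eq}
\dv(a\nabla u)=V'(u)-\ell\chi G'(u),\qquad a=\alpha(|\nabla u|^2),
\end{equation}
under the following assumptions.
\begin{itemize}
\item The function $\alpha$ is smooth and positive on $[0,\infty)$. With $a'=\alpha'(|\nabla u|^2)$, the quantity $\beta=2a'|\nabla u|^2/a$ lies in $[-1,\beta_0]$.
\item The functions $V,G\in C^2(\R)$ are smooth near each value of $u$, with $G(0)=0$ and $G'\ge0$, and $\ell$ is a constant.
\item Either $\chi\equiv1$, or $\chi\in C_0^\infty(\G)$ and $\chi\ge0$.
\item The function $u$ and its Euclidean derivatives of order at most two decay faster than any power of $|z|+|t|$.
\end{itemize}
A nonconstant $\chi$ will be needed only for Theorem \ref{T:iso}.

Let $\nu=\nabla u/|\nabla u|$, with $\nu=0$ where $\nabla u=0$, and let $A=\mathrm{Id}+\beta\,\nu\otimes\nu\ge0$. Here $x\otimes y$ is the map $\xi\mapsto\langle y,\xi\rangle x$. For linear maps defined on $\R^{m+k}$ we use the Hilbert--Schmidt product, as well as
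\[
\langle S,S'\rangle_A=\langle S,S'\rangle+\beta\langle S\nu,S'\nu\rangle,\qquad |S|_A^2=\langle S,S\rangle_A .
\]
Maps defined on $\R^m$ are extended by zero to $\R^{m+k}$. The linearization of \eqref{eq} is
\[
\cL\psi=\dv(aA\nabla\psi)-\big(V''(u)-\ell\chi G''(u)\big)\psi ,
\]
and $\cQ(\psi,\psi')=-\int\psi'\cL\psi$ extends to a bounded symmetric form on $H^1$.

\begin{definition}
The solution $u$ is \emph{stable} if $\cQ(\psi,\psi)\ge0$ for every $\psi\in H^1$ such that $\int\chi G'(u)\psi=0$.
\end{definition}

These assumptions are preserved by left translation of the pair $(u,\chi)$.

\subsection{A Bochner type identity for the angular momentum}

We write $r=|z|$, $\theta=z/r$, $\lambda=\nabla_tu$, $D=r\nabla$, and
\[
\phi=|z\wedge\nabla_zu|,\qquad \Omega=\{\phi>0\}.
\]
Thus $u$ is radial if and only if $\Omega$ is empty. On $\Omega$ there is a smooth unit vector $e\perp\theta$ such that $z\wedge\nabla_zu=\phi\,\theta\wedge e$. Let $\Pi_0$ and $\Pi$ be the orthogonal projections of $\R^m$ onto $\theta^\perp$ and $\{\theta,e\}^\perp$. Then
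\begin{equation}\label{frame}
D\theta=\Pi_0,\qquad De=M-\theta\otimes e,\qquad\text{where } M=\Pi De .
\end{equation}
Put $v_j=\Pi J_j\theta$ and $w_j=\Pi J_je$. For $\xi\in\R^k$, let $v_\xi=\sum\xi_jv_j$ and $w_\xi=\sum\xi_jw_j$. We split $\{\theta,e\}^\perp$ orthogonally as $\cV\oplus\cW$, where $\cV=\mathrm{span}(v_j)$, and denote the projections by $P_\cV$ and $P_\cW$. Since $(X_iu)_i=\nabla_zu+J_\lambda z$, we have
\begin{equation}\label{Pinu}
\Pi\nabla u=rv_\lambda,\qquad P_\cW\nu=0 .
\end{equation}

\begin{lemma}\label{L:B}
At each point of $\Omega$ there is a unique skew-symmetric matrix $B=\Pi B\Pi$ with $Bv_j=w_j$ for all $j$ and $P_\cW BP_\cW=0$. It satisfies
\[
|B|^2\le2k,\qquad B\nabla u=rw_\lambda,\qquad |B\nu|=|\Pi\nu|,\qquad
\langle M,B\rangle=r^2\sum_j\langle w_j,Z_je\rangle .
\]
Moreover, $P_\cW MP_\cW$ is symmetric.
\end{lemma}

\begin{proof}
With $s_\xi=\langle J_\xi\theta,e\rangle$ we have $v_\xi=J_\xi\theta-s_\xi e$ and $w_\xi=J_\xi e+s_\xi\theta$. Hence
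\[
|v_\xi|^2=|w_\xi|^2=|\xi|^2-s_\xi^2,\qquad \langle v_\xi,w_\xi\rangle=0 .
\]
So $v_\xi\mapsto w_\xi$ is a well defined isometry on $\cV$, and its compression to $\cV$ is skew. This determines $B$, and $|B|^2\le2|BP_\cV|^2\le2k$. The next two identities follow from \eqref{Pinu}.

For $x,y\in\{\theta,e\}^\perp$, let $\partial_x$ be the Euclidean derivative in the direction $(x,0)$. Then
\[
\langle Mx,y\rangle=r\langle\partial_xe,y\rangle+r^2\sum_j\langle v_j,x\rangle\langle Z_je,y\rangle .
\]
Differentiating $\nabla_zu=(\partial_ru)\theta+(\phi/r)e$ gives
\[
\phi\langle\partial_xe,y\rangle=r\nabla_z^2u(x,y)-(\partial_ru)\langle x,y\rangle .
\]
The first term in $\langle Mx,y\rangle$ is therefore symmetric in $x,y$. The last two assertions follow.
\end{proof}

\begin{proposition}[Bochner type identity]\label{P:bochner}
On $\Omega$ we have
\[
\cL\phi=\frac{a\phi}{r^2}\,K-\ell G'(u)\langle\theta\wedge e,z\wedge\nabla_z\chi\rangle,
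\qquad K=m-2-|B|^2+|M-B|_A^2 .
\]
In particular $K\ge m-2-2k>0$.
\end{proposition}

\begin{proof}
For a constant skew-symmetric matrix $S$, the field $\Theta_S=\langle Sz,\nabla_z\rangle$ is divergence free, and $[\Theta_S,\Theta_{S'}]=\Theta_{[S',S]}$. In the formula
\[
\langle\nabla g,\nabla h\rangle=\langle\nabla_zg,\nabla_zh\rangle+(r^2+\eps^2)\langle\nabla_tg,\nabla_th\rangle+\sum_j\big(\Theta_{J_j}g\,Z_jh+\Theta_{J_j}h\,Z_jg\big),
\]
the first two terms are invariant under rotations of $z$. With $S_j=[J_j,S]$ we deduce
\begin{equation}\label{comm}
\Theta_S\langle\nabla g,\nabla h\rangle=\langle\nabla\Theta_Sg,\nabla h\rangle+\langle\nabla g,\nabla\Theta_Sh\rangle+\sum_j\big(\Theta_{S_j}g\,Z_jh+\Theta_{S_j}h\,Z_jg\big).
\end{equation}
Test \eqref{eq} against $\Theta_S\psi$, with $\psi\in C_0^\infty$, and use \eqref{comm}. Writing $h_j=\Theta_{S_j}u$, we obtain
\begin{equation}\label{LTheta}
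\cL\Theta_Su=-\sum_j\Big[Z_j(ah_j)+\Theta_{S_j}(a\lambda_j)+\dv(2a'\lambda_jh_j\nabla u)\Big]-\ell G'(u)\Theta_S\chi .
\end{equation}

Now fix a point of $\Omega$, and let $S$ be the value of $e\otimes\theta-\theta\otimes e$ there. At that point $S_j\theta=w_j$ and $S_je=-v_j$. Hence $h_j=\phi\langle S_j\theta,e\rangle$ vanishes at the point, and for any first order derivative $\partial$,
\[
\partial h_j=\phi\big(\langle v_j,\partial\theta\rangle+\langle w_j,\partial e\rangle\big).
\]
Let $U$ be the vector field $\langle\nabla u,\nabla\,\cdot\,\rangle$. By \eqref{Pinu}, $\Pi U\theta=v_\lambda$. Therefore
\[
Z_jh_j=\phi\langle w_j,Z_je\rangle,\qquad H:=\sum_j\lambda_jUh_j=\phi\big(|w_\lambda|^2+\langle w_\lambda,Ue\rangle\big).
\]
Applying \eqref{comm} to each $S_j$, and writing $S_\lambda=\sum\lambda_jS_j$, we also get
\[
\sum_j\lambda_j\Theta_{S_j}|\nabla u|^2=2H+2\phi\langle[J_\lambda,S_\lambda]\theta,e\rangle=2H-4\phi|w_\lambda|^2 .
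\]
Since $\Theta_{S_j}\lambda_j=Z_jh_j$, the sum in \eqref{LTheta} equals
\begin{align*}
2a\sum_jZ_jh_j+4a'\big(H-\phi|w_\lambda|^2\big)
&=2a\phi\sum_j\langle w_j,Z_je\rangle+4a'\phi\langle w_\lambda,Ue\rangle\\
&=\frac{2a\phi}{r^2}\langle M,B\rangle_A ,
\end{align*}
by Lemma \ref{L:B}. On the other hand $|\theta\wedge e|=1$, so at the chosen point
\[
\cL\Theta_Su=\big\langle\theta\wedge e,\cL(\phi\,\theta\wedge e)\big\rangle=\cL\phi-\frac{a\phi}{r^2}|D(\theta\wedge e)|_A^2 .
\]
It remains to note that $|D(\theta\wedge e)|_A^2=|\Pi|_A^2+|M|_A^2$ by \eqref{frame}, and that
\[
|\Pi|_A^2=m-2+\beta|B\nu|^2=m-2-|B|^2+|B|_A^2 .\qedhere
\]
\end{proof}

\subsection{A weighted Poincar\'e inequality}

We introduce the finite measure $d\sigma=a\phi^2r^{-2}\,dz\,dt$ on $\Omega$, and the numbers
\[
N=\int\chi G'(u)\,\phi,\qquad \cE=|\ell|\int G'(u)\,\phi\,|z\wedge\nabla_z\chi| .
\]
When $N>0$, let $\omega$ be the probability measure with density $\chi G'(u)\phi/N$. We write $\omega(g)=\int g\,d\omega$. An integration by parts gives
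\begin{equation}\label{mean}
N\,\omega(\theta\wedge e)=-\int G(u)\,z\wedge\nabla_z\chi .
\end{equation}

Call a function $g$ on $\Omega$ \emph{admissible} if it is bounded, locally Lipschitz, and $Dg\in L^2(\sigma)$. Since
\[
|\nabla(z\wedge\nabla_zu)|^2=|\nabla\phi|^2+\phi^2r^{-2}\big(m-2+|M|^2\big)
\]
is integrable, the components of $\theta$ and $e$ are admissible, and $K\in L^1(\sigma)$.

\begin{proposition}\label{P:poinc}
If $g,h$ are admissible, then $\phi g,\phi h\in H^1$ and
\begin{equation}\label{picone}
\Big|\cQ(\phi g,\phi h)-\int\big(\langle Dg,Dh\rangle_A-Kgh\big)\,d\sigma\Big|\le\|g\|_\infty\|h\|_\infty\,\cE .
\end{equation}
If $u$ is stable and $N>0$, then
\begin{equation}\label{poinc}
\int K\,(g-\omega(g))^2\,d\sigma\le\int|Dg|_A^2\,d\sigma+4\|g\|_\infty^2\,\cE .
\end{equation}
\end{proposition}

\begin{proof}
If $g$ and $h$ have compact support in $\Omega$, integration by parts gives
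\[
\cQ(\phi g,\phi h)=\int\langle Dg,Dh\rangle_A\,d\sigma-\int gh\,\phi\cL\phi ,
\]
and Proposition \ref{P:bochner} yields \eqref{picone}. In general, multiply $g$ and $h$ by $\zeta_\eta=(1-\eta/\phi)_+$, which has compact support in $\Omega$. As $\eta\to0$, we have $\zeta_\eta\uparrow1$ on $\Omega$, and
\[
\phi|\nabla\zeta_\eta|=(\eta/\phi)\,|\nabla\phi|\,\mathbf 1_{\{\phi>\eta\}}\longrightarrow0\quad\text{in }L^2
\]
by dominated convergence. So we may pass to the limit. Finally, \eqref{poinc} follows from \eqref{picone} and stability applied to $\phi\,(g-\omega(g))$.
\end{proof}

\subsection{Instability in balanced position}

\begin{proposition}\label{P:key}
There is $\delta\in(0,1/m)$, depending only on $m,k,\Lambda$, with the following property. If $u$ is stable, $N>0$, and
\begin{equation}\label{small}
\cE\le\delta\,\sigma(\Omega),\qquad|\omega(\theta\wedge e)|\le\delta ,
\end{equation}
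then $\omega(\theta+Ie)\ne0$.
\end{proposition}

\begin{proof}
Put $f=\theta+Ie$ and suppose that $\omega(f)=0$. After dividing $\cQ$, $\cE$ and $\sigma$ by $\sigma(\Omega)$, we may assume $\sigma(\Omega)=1$ and $\cE\le\delta$. The constants in $O(\delta)$ depend only on $m$. Let
\[
Y=M-B,\qquad s=\langle I\theta,e\rangle\in[-1,1],
\]
so that $|f|^2=2-2s$. Steps 1 to 3 treat (D.1) and (D.2), and Step 4 treats (D.3).

\medskip
\textbf{Step 1.} Suppose that $I$ commutes with every $J_j$. Then $\phi s=\Theta_Iu$, and \eqref{LTheta} gives $\cL(\phi s)=-\ell G'(u)\Theta_I\chi$. Hence $|\cQ(\phi s,\phi)|\le\delta$. By \eqref{picone}, and by \eqref{poinc} applied to the components of $f$,
\begin{equation}\label{lower}
\int Ks\,d\sigma=O(\delta),\qquad \int|Df|_A^2\,d\sigma\ge2\int K\,d\sigma-O(\delta).
\end{equation}
We shall contradict this with a pointwise bound.

By \eqref{frame}, $Df=T+IY$, where $T=\Pi_0+I(B-\theta\otimes e)$. Put
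\[
\tilde I=\Pi I\Pi-P_\cW IP_\cW,\qquad
C=B-\Pi I\Pi_0+P_\cW IP_\cW=B-\tilde I-(\Pi Ie)\otimes e .
\]
As for $B$, we have $|\tilde I|^2\le2k$. Since $P_\cW YP_\cW$ is symmetric and $P_\cW\nu=0$, we have $\langle P_\cW IP_\cW,Y\rangle_A=0$. Together with $Y=\Pi Y$, this gives $\langle T,IY\rangle_A=\langle C,Y\rangle_A$. So for every $\gamma>0$,
\begin{equation}\label{young}
|Df|_A^2\le|T|_A^2+\gamma^{-1}|C|_A^2+(1+\gamma)|Y|_A^2 .
\end{equation}
Expanding the squares, and using $|B\nu|=|\Pi\nu|$, we find
\begin{equation}\label{norms}
\begin{aligned}
|T|^2&=m+|B|^2-2\langle\tilde I,B\rangle-2s, &\qquad |T\nu|&\le2,\\
|C|^2&=|B-\tilde I|^2+1-s^2, & |C\nu|&\le2 .
\end{aligned}
\end{equation}

\medskip
\textbf{Step 2.} Assume (D.2). By \eqref{norms},
\[
|T|_A^2+|C|_A^2\le m+14k+2+8\beta_0\le2(m-2-2k)-2 .
\]
Thus \eqref{young} with $\gamma=1$ gives $|Df|_A^2\le2K-2$. This contradicts \eqref{lower} for small $\delta$.

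\medskip
\textbf{Step 3.} Assume (D.1). The set $\{|s|=1\}$ is null. Indeed, on it $e=\pm I\theta$ and $\cV=0$. At almost every one of its points $P_\cW MP_\cW=\pm\Pi I\Pi$ would then be skew and nonzero, contrary to Lemma \ref{L:B}.

Where $|s|<1$, we have
\[
B=\frac{w_1\otimes v_1-v_1\otimes w_1}{1-s^2},\qquad K=m-4+|Y|_A^2 .
\]
Since $\Pi Iv_1=-sw_1$, we get $\tilde I=-sB$ and $C=(1+s)B-w_1\otimes e$. In particular $CC^T=(1+s)^2BB^T+w_1\otimes w_1$, and
\[
|T|^2=m+2+2s,\qquad |C|^2=(1+s)(3+s),\qquad|C\nu|^2\le2(1+s).
\]
Take $\gamma=1+s/2\in[\frac12,\frac32]$ in \eqref{young}. As $m-4\ge10+8\beta_0$,
\begin{align*}
(1+\gamma)K-|Df|_A^2&\ge\gamma(10+8\beta_0)-6-2s-4\beta_0-\frac{(1+s)(3+s+2\beta_0)}\gamma\\
&=\frac{1+s+s^2/2}\gamma+2\beta_0(1+s)\Big(2-\frac1\gamma\Big)\ \ge\ \frac13 .
\end{align*}
So $|Df|_A^2\le2K+\frac12Ks-\frac13$, which again contradicts \eqref{lower} for small $\delta$.

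\medskip
\textbf{Step 4.} Assume (D.3). Now $\Theta_I$ need not be a Killing field. We show instead that $\omega(\theta)$ and $\omega(e)$ are both small.

By \eqref{RH}, $k\le0.021m$, so $d:=m-2-2k\ge0.956m$. Put
\[
y^2=\int|Y|_A^2\,d\sigma\quad(y\ge0),\qquad \bar K=\int K\,d\sigma\ge d+y^2,
\]
and let $\pi$ be the probability measure $K\sigma/\bar K$. Let $\tau=0.033$, so that $\Lambda/d\le1/956<\tau^2$. If $g$ is a $1$-Lipschitz function of $\theta$, then $|Dg|_A^2\le\Lambda$. For small $\delta$, \eqref{poinc} therefore gives
\begin{equation}\label{conc}
\|g-\omega(g)\|_{L^2(\pi)}\le\tau .
\end{equation}

Let $\theta_0=\omega(\theta)$ and $e_0=\omega(e)$. Since $\theta_0=-Ie_0$, these vectors are orthogonal and have the same length $\rho\le1$. We claim that $\rho\le0.29$. We may assume $\rho>0$. Let $\xi$ be the orthogonal projection of $\theta-\theta_0$ onto the plane spanned by $\theta_0$ and $e_0$. Apply \eqref{conc} to the two components of $\xi$, and then to $|\xi|$. This gives
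\[
\|\xi\|_{L^2(\pi)}\le\sqrt2\,\tau,\qquad \omega(|\xi|)\le(1+\sqrt2)\,\tau .
\]
Now pair the identity
\[
\theta_0\wedge e_0=\omega(\theta\wedge e)-\omega\big((\theta-\theta_0)\wedge e\big)
\]
with the unit bivector $\rho^{-2}\theta_0\wedge e_0$. We get $\rho^2\le\delta+(1+\sqrt2)\tau<0.08$ for small $\delta$, which proves the claim.

By \eqref{conc} again, $\pi(|\theta-\theta_0|^2)=1-\rho^2-2\pi(\langle\theta-\theta_0,\theta_0\rangle)\ge1-\rho^2-2\rho\tau$. Also $|e-e_0|\ge1-\rho$. Hence
\begin{equation}\label{var}
\pi\big(|\theta-\theta_0|^2+|e-e_0|^2\big)\ge2-2\rho(1+\tau)\ge1.4 .
\end{equation}
On the other hand, \eqref{frame} and the bounds $|B|_A^2\le2k+\beta_0$ and $2y\sqrt d\le\bar K$ give
\begin{align*}
\int\big(|D\theta|_A^2+|De|_A^2\big)\,d\sigma&\le m+2\beta_0+\big(y+\sqrt{2k+\beta_0}\big)^2\\
&\le\bar K\Big(1+\frac{4k+3\Lambda}d+\sqrt{\frac{2k+\Lambda}d}\Big)\le1.32\,\bar K .
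\end{align*}
For small $\delta$, this and \eqref{var} contradict \eqref{poinc}, summed over the components of $\theta$ and $e$.
\end{proof}

\subsection{Choice of the axis}

For $c\in\R^m$ and a function $g$ on $\G$, put $g_c(x)=g((-c,0)\cdot x)$. We denote by $N_c,\omega_c,\sigma_c,\dots$ the objects attached to the pair $(u_c,\chi_c)$.

\begin{proposition}\label{P:axis}
Let $u$ be stable and $R>0$. Suppose that $N_c>0$ for $|c|\le R$, and that
\begin{equation}\label{far}
\omega_c(|\theta-c/R|)\le\tfrac14\qquad\text{for }|c|=R .
\end{equation}
Then \eqref{small} fails for $(u_c,\chi_c)$ for some $|c|\le R$.
\end{proposition}

\begin{proof}
Suppose not. The map $\Phi(c)=\omega_c(\theta+Ie)$ is continuous by dominated convergence, because $\phi\theta$ and $\phi e$ are continuous in $(c,z,t)$. We have $\langle\theta+Ie,\theta\rangle=1-s$ and $|\omega_c(s)|\le\sqrt m\,|\omega_c(\theta\wedge e)|<\frac12$. So for $|c|=R$,
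\[
\langle\Phi(c),c/R\rangle\ge1-\omega_c(s)-2\,\omega_c(|\theta-c/R|)>0 .
\]
By Brouwer's theorem $\Phi$ has a zero. This contradicts Proposition \ref{P:key}.
\end{proof}

\begin{theorem}\label{T:radial}
If $\chi\equiv1$, every stable solution has a radial left translate.
\end{theorem}

\begin{proof}
Suppose that $N_c>0$ for every $c$. Then $G(u)\not\equiv0$. Since $\cE=0$, \eqref{mean} shows that \eqref{small} holds for every $c$. At the point $(c,0)\cdot(z,t)$, the function $\phi$ attached to $u_c$ equals
\[
\big|(z+c)\wedge\big((X_iu)_i-J_\lambda(z+c)\big)\big| ,
\]
where $X_iu$ and $\lambda$ are evaluated at $(z,t)$. After division by $|c|^2$, this tends to $|\lambda|$ as $|c|\to\infty$, with an integrable majorant. Moreover $\int G'(u)|\lambda|=\int|\nabla_tG(u)|>0$. Hence \eqref{far} holds for large $R$, contrary to Proposition \ref{P:axis}.

After a translation we thus have $N=0$. Then $\phi$ itself satisfies the constraint, and $0\le\cQ(\phi,\phi)=-\int K\,d\sigma$. Since $K>0$, the set $\Omega$ is empty.
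\end{proof}

\section{Isoperimetric and Sobolev inequalities}

We continue to assume $D(p)$, with $p=1$ in Section 3.2 and $p=2$ in Section 3.4.

\subsection{Riemannian approximations}

Call a function on $\R$ a \emph{smooth step} if it is smooth, nondecreasing, zero on a neighborhood of $(-\infty,0]$, and constant near $+\infty$. For $\eps>0$ and a smooth step $W$, put
\[
F_\eps(\tau)=(\eps^4+\tau^2)^{p/2}-\eps^{2p}+\eps\tau^2,\qquad
\cF_\eps(u)=\int\big(F_\eps(|\nabla u|)+\eps u^2+W(u)\big).
\]

\begin{lemma}\label{L:approx}
Let $G$ be a smooth step, let $\chi$ be as in Section 2, and let $b>0$. Suppose that some function with finite $\cF_\eps$ satisfies $\int\chi G(u)\ge b$. Then $\cF_\eps$ has a minimizer $u\ge0$ under this constraint. If $\chi G'(u)\not\equiv0$, which is automatic when $\chi\equiv1$, then $u$ is a stable solution of \eqref{eq} with
\[
\alpha(h)=p(\eps^4+h)^{p/2-1}+2\eps,\qquad V(u)=\eps u^2+W(u).
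\]
\end{lemma}

\begin{proof}
We may assume $b=1$. Let $\iota$ be the infimum. By truncation, there is a minimizing sequence $u_j\ge0$ bounded in $L^\infty$. Both $u_j$ and $\nabla u_j$ are then bounded in $L^2\cap L^{\max(p,2)}$. If $\chi$ has compact support, any weak limit is a minimizer, by Rellich's theorem and lower semicontinuity.

If $\chi\equiv1$, we use concentration-compactness \cite{Li}. First,
\begin{equation}\label{subadd}
\cF_\eps(g)>\iota\,\vartheta\qquad\text{whenever } g\ne0\text{ and }\vartheta=\int G(g)<1 .
\end{equation}
This is clear if $\vartheta=0$. Otherwise $g(\vartheta^{1/Q}z,\vartheta^{2/Q}t)$ satisfies the constraint and has energy less than $\cF_\eps(g)/\vartheta$.

Cover $\G$ by left translates of a ball, with bounded overlap. For small $\gamma>0$ we have $G(u_j)\le Cu_j^{2+\gamma}$, and the local Sobolev inequality gives
\[
1\le C\|u_j\|_{H^1}^2\sup_{\mathcal B}\|u_j\|_{L^{2+\gamma}(\mathcal B)}^{\gamma},
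\]
where $\mathcal B$ runs over the cover. So, after left translations, a subsequence converges weakly and almost everywhere to some $u\ne0$.

Suppose that $\vartheta=\int G(u)<1$. Let $0\le\zeta_R\le1$ vanish on the Riemannian ball of radius $R$, equal $1$ outside the ball of radius $2R$, and satisfy $|\nabla\zeta_R|\le1/R$. Then $\liminf_j\int G(\zeta_Ru_j)\ge1-\vartheta$, so $\liminf_j\cF_\eps(\zeta_Ru_j)\ge(1-\vartheta)\iota$. Also $\cF_\eps(\zeta_Ru_j)$ exceeds the energy of $u_j$ outside the smaller ball by at most $C/R$. Using lower semicontinuity on that ball and letting $R\to\infty$, we get $\iota\ge\cF_\eps(u)+(1-\vartheta)\iota$. This contradicts \eqref{subadd}. Thus $u$ is a minimizer. Since $G(u)$ is not constant, $G'(u)\not\equiv0$.

In both cases the Lagrange multiplier rule gives \eqref{eq} in the weak sense, and $\beta$ lies between $0$ and $p-2$. As $\eps>0$, this is a nondegenerate elliptic equation with growth exponent $\max(p,2)$ and bounded right-hand side. By the $C^{1,\gamma}$ estimates of \cite{To} and Schauder theory, $u$ is smooth. By left invariance, all its left invariant derivatives are bounded. Hence $u\to0$ at infinity, and $\dv(a\nabla u)=2\eps u$ outside a compact set. The usual exponentially weighted energy estimate and Schauder estimates now show that $u$ and its left invariant derivatives decay exponentially in the Riemannian distance. This gives the required decay, because $|z|+|t|$ grows at most polynomially in that distance. Finally, stability is the second order condition for a constrained minimum, extended from $C_0^\infty$ to $H^1$ by density.
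\end{proof}

\subsection{Isoperimetric sets}

\begin{proof}[Proof of Theorem \ref{T:iso}]
Let $E$ be isoperimetric. We take it open and bounded with $|\partial E|=0$, and put $q=Q/(Q-1)$. We use the approximation, compactness and coarea theorems for horizontal $BV$ functions from \cite{GN}. By the coarea formula and the minimality of $E$,
\begin{equation}\label{FF}
\|g\|_q\le\frac{|E|^{1/q}}{P(E)}\int\sqrt{\Gamma(g)}\qquad\text{whenever } g,\sqrt{\Gamma(g)}\in L^1 .
\end{equation}

\medskip
\textbf{Step 1.} We approximate $\mathbf 1_E$ by stable solutions. Choose $\chi\in C_0^\infty$ with $0\le\chi\le1$ and $\{\chi=1\}=\overline E$. Its Euclidean differential $d\chi$ vanishes on $\overline E$. Choose a smooth step $G$, constant on $[2,\infty)$, such that $G(1)=1$ and $G(x)<x^q$ for all other $x>0$. Then $G'(1)=q$.

Let $u_\eps$ minimize $\cF_\eps$, with $p=1$ and $W=0$, under the constraint $\int\chi G(u)\ge|E|$. By truncation, $0\le u_\eps\le2$. There are $g_j\in C_0^\infty$ with $g_j\to\mathbf 1_E$ in $L^1$ and $\int\sqrt{\Gamma(g_j)}\to P(E)$. For any $\eta>0$, the function $(1+\eta)g_j$ satisfies the constraint when $j$ is large. Therefore
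\begin{equation}\label{limsup}
\limsup_{\eps\to0}\cF_\eps(u_\eps)\le P(E).
\end{equation}

Let $v_\eps=(u_\eps-\eps^{1/4})_+$. Then
\begin{equation}\label{trunc}
\sqrt{\Gamma(v_\eps)}\le F_\eps(|\nabla u_\eps|)+\eps^2\,\mathbf 1_{\{u_\eps>\eps^{1/4}\}} .
\end{equation}
The last term has integral $O(\eps^{1/2})$, because $\eps\int u_\eps^2$ is bounded. Along a sequence $\eps\to0$, both $v_\eps$ and $u_\eps$ thus converge in $L^1_{loc}$ to a function $v$. By \eqref{FF} and \eqref{limsup},
\[
\int v^q\le|E|\le\int\chi G(v).
\]
The choice of $G$ and $\chi$ now forces $v=\mathbf 1_E$.

It follows that $\int\chi G'(u_\eps)u_\eps\to q|E|$. In particular $u_\eps$ is a stable solution for small $\eps$. Testing \eqref{eq} with $u_\eps$ gives
\[
0\le\ell\int\chi G'(u_\eps)u_\eps=\int\big(a|\nabla u_\eps|^2+2\eps u_\eps^2\big)\le2\cF_\eps(u_\eps),
\]
so the multipliers $\ell$ remain bounded.

\medskip
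\textbf{Step 2.} We show that the errors caused by $\chi$ tend to zero. By \eqref{limsup}, \eqref{trunc} and lower semicontinuity of the variation, the integral of $F_\eps(|\nabla u_\eps|)$ outside any neighborhood of $\overline E$ tends to zero. Since $1/a\le F_\eps(|\nabla u_\eps|)+\eps^2$ and $d\chi=0$ on $\overline E$,
\[
\int_{\operatorname{supp}\chi}\frac1a\le C,\qquad\int\frac{|d\chi|^2}a\to0,\qquad\int G(u_\eps)\,|d\chi|\to0 .
\]
Fix $R$, depending only on $\chi$, such that $|\theta-c/R|\le\frac14$ on the support of $\chi_c$ whenever $|c|=R$. The Cauchy--Schwarz inequality and \eqref{mean} give, uniformly for $|c|\le R$,
\[
N_c\le C\,\sigma_c(\Omega_c)^{1/2},\qquad \cE_c\le o(1)\,\sigma_c(\Omega_c)^{1/2},\qquad N_c\,|\omega_c(\theta\wedge e)|=o(1).
\]

\medskip
\textbf{Step 3.} Suppose that $\inf_{|c|\le R}N_c$ stays bounded away from zero along a subsequence. Then so does $\sigma_c(\Omega_c)$, and \eqref{small} eventually holds for all $|c|\le R$. Proposition \ref{P:axis} excludes this.

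Hence, along a subsequence, there are points $c_\eps\to c$ with $N_{c_\eps}\to0$. The functions $h_\eps=(\chi G(u_\eps))_{c_\eps}$ converge to $(\mathbf 1_E)_c$ in $L^1$, and
\[
\int|z\wedge\nabla_zh_\eps|\le N_{c_\eps}+C\int G(u_\eps)\,|d\chi|\longrightarrow0 .
\]
So $z\wedge\nabla_z(\mathbf 1_E)_c=0$ in the sense of distributions, and a left translate of $E$ is radial.

By \cite[Theorem 1.1]{FM}, every minimizer of the isoperimetric ratio among radial sets has the form stated in Theorem \ref{T:iso}, up to a vertical translation and a null set. This completes the proof.
\end{proof}

\subsection{A P\'olya--Szeg\H{o} type principle and best constants}

\begin{proof}[Proof of Theorem \ref{T:PS}]
We may assume $\int G(u)>\eta$, since otherwise $v=0$ works. For $\gamma>0$, let $T(x)=\min((x-2\gamma)_+,\max u)$. By one-sided mollification of $G\circ T$ and $W\circ T$, we find smooth steps $\tilde G,\tilde W$ such that, for $x\ge0$,
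\[
G(T(x-\gamma))\le\tilde G(x)\le G(T(x)),\qquad W(T(x))\le\tilde W(x)\le W(x).
\]
Fix $\gamma$ so small that $b=\int\tilde G(u)\ge\int G(u)-\eta$.

Let $u_\eps$ be the minimizer given by Lemma \ref{L:approx} for $\tilde G$, $\tilde W$, $b$ and $\chi\equiv1$. By Theorem \ref{T:radial}, we may take it radial. Then $v=T(u_\eps)$ is radial, Lipschitz and compactly supported, and $\int G(v)\ge b$. Since $\tau^p\le F_\eps(\tau)+\eps^{2p}$,
\[
\int\big(\Gamma(v)^{p/2}+W(v)\big)\le\cF_\eps(u_\eps)+\eps^{2p}\,|\{u_\eps>2\gamma\}|\le\Big(1+\frac{\eps^{2p-1}}{4\gamma^2}\Big)\cF_\eps(u).
\]
As $\eps\to0$, the right-hand side tends to $\int(\Gamma(u)^{p/2}+\tilde W(u))$. So $v$ satisfies both inequalities for small $\eps$.

Finally, replace $v(z,\cdot)$ by its symmetric decreasing rearrangement in $\R^k$, for each $z$. The result is cylindrical, Lipschitz, compactly supported and equimeasurable with $v$. This rearrangement does not increase $\int(|\nabla_zv|^2+|z|^2|\nabla_tv|^2)^{p/2}$, because the coefficient $|z|^2$ is independent of $t$ (see \cite{BS}). We conclude by \eqref{grushin}.
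\end{proof}

\begin{proof}[Proof of Corollary \ref{C:sharp}]
For $q=p^*$, assertion (1) is Theorem \ref{T:PS} with $G(x)=x^q$ and $W=0$. For $q<p^*$, take $W(x)=x^r$. The theorem shows that
\[
\inf\Big\{\int\big(\Gamma(f)^{p/2}+|f|^r\big):\ \|f\|_q=1\Big\}
\]
is unchanged when $f$ is required to be cylindrical. Optimizing over dilations expresses this infimum, in either class, as the same strictly decreasing function of the best constant. This proves (1). Assertion (3) follows in the same way, with $p=2$, $G(x)=x^2$ and $W=\mathbf 1_{(0,\infty)}$, since $D(p)$ implies $D(2)$.

For (2), take a cylindrical optimizing sequence $v_j$ with $\|v_j\|_{p^*}=1$. By \cite{Va}, every normalized optimizing sequence for the Sobolev inequality with $1<p<Q$ is relatively compact in the homogeneous Sobolev space, after dilations and left translations. Dilations preserve cylindrical functions. So we may assume that $f_j(x)=v_j(x_j^{-1}\cdot x)$ converges, for some points $x_j\in\G$. The identity $v_j(-x)=v_j(x)$ becomes $f_j(2x_j-x)=f_j(x)$. Since the densities $|f_j|^{p^*}$ are tight, the points $x_j$ are bounded. A subsequence of $v_j$ therefore converges, and its limit is a cylindrical extremal.
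\end{proof}

\subsection{Ground states}

\begin{proof}[Proof of Theorem \ref{T:ground}]
If $u$ is a minimizer, so is $|u|$. By subelliptic regularity and the Harnack inequality, we may assume that $u$ is smooth and positive, tends to zero at infinity, and solves $Lu=u-\ell u^{q-1}$. Comparison with $\exp(-\gamma(|z|^4+|t|^2)^{1/4})$, for small $\gamma>0$, gives exponential decay. By the Harnack inequality and interior estimates, each left invariant derivative of $u$ is bounded by a constant times $u$.

Thus $u$ is a stable solution with $\eps=0$, $\alpha=1$, $\chi\equiv1$, $V(x)=x^2/2$ and $G(x)=x_+^q/q$. By Theorem \ref{T:radial}, we may assume that it is radial. After a vertical translation, we may also assume $\int t\,u^q=0$.

We finish with the reflection argument of Lopes \cite{Lo}. Given a unit vector $\xi\in\R^k$, choose a hyperplane $\{\langle t,\xi\rangle=c\}$ that bisects $\int u^q$. Extend each half of $u$ evenly across it. By \eqref{grushin}, the average of the two resulting energies is the energy of $u$, so both extensions are minimizers. On the connected set $\{z\ne0\}$, they and $u$ are positive solutions of the elliptic equation
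\[
\Delta_zu+|z|^2\Delta_tu=u-\ell u^{q-1}.
\]
They are therefore real analytic there, and so they coincide. Hence $u$ is symmetric about the hyperplane, and the normalization gives $c=0$. As $\xi$ was arbitrary, $u$ is cylindrical.
\end{proof}

\end{document}
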